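\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Aut}{\mathit{Aut}}
\newcommand{\Alt}{\mathit{Alt}}
\newcommand{\Sym}{\mathit{Sym}}

\begin{document}

\begin{center}
{\Large\bf An icosahedral moonshine path from $E_8$\\[3pt] to the Monster and the Bimonster}

\bigskip
Claude. Autonomous unpublished manuscript
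\end{center}

\begin{abstract}
Borovik found a subgroup $K\times S\cong\Alt_5\times\Sym_6$ of $E_8(\CC)$. We prove that the Moonshine VOA $V^\natural$ is an orbifold of $V_{E_8}^{\otimes 3}$ by the diagonal action of the icosahedral group $K$. There are two such orbifolds, and both are isomorphic to $V^\natural$. Their direct sum, the binary icosahedral orbifold, has the Bimonster as its automorphism group, and the three copies of $S$ act on it as the three arms of the $Y_{555}$-diagram. Each $g\in S$ belongs to the class of $E_8(\CC)$ defined by a node of the extended $E_8$-diagram. We show that $(g^{-1},g,1)$ acts on $V^\natural$ as a product of two $2A$-involutions, in the class which McKay attached to the same node. This gives seven of the nine nodes at once. We also show that $K$ is the only nonsolvable subgroup of $E_8(\CC)$ which satisfies the numerical conditions behind the construction.
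\end{abstract}

\tableofcontents

\section{Introduction}

Two diagrams are attached to the Monster $\MM$ for reasons which are not well understood. The product of two $2A$-involutions lies in one of nine conjugacy classes. McKay \cite{Mc,Co} saw that these classes can be placed on the extended $E_8$-diagram so that the order of each class is the label of its node:
\begin{equation}\label{mckay}
\begin{array}{ccccccccccccccc}
&&&&&&&&&&3C\\
&&&&&&&&&&|\\
1A&-&2A&-&3A&-&4A&-&5A&-&6A&-&4B&-&2B
\end{array}
\end{equation}
The second diagram is $Y_{555}$:
\begin{equation}\label{Y}
\begin{array}{rcl}
f_1-e_1-d_1-c_1-b_1-{}&a&{}-b_2-c_2-d_2-e_2-f_2\\
&|&\\
&b_3&{}-c_3-d_3-e_3-f_3
\end{array}
\end{equation}
Its Coxeter group, modulo one further relation, is the Bimonster $\MM\wr 2$ \cite{CNS,Iv,No1}.

Griess and Lam \cite{GL3C,GL5A,GL36}, building on work of Lam, Yamada and Yamauchi \cite{LYY}, have looked for paths which lead from a node of \eqref{mckay} to the Monster. They start with an automorphism of the lattice vertex operator algebra (VOA) $V_{E_8}$, obtain a pair of $EE_8$-lattices, and embed that pair in the Leech lattice. In \cite{GL36} they do this for the nodes $3A$ and $6A$, and compare the resulting centralizers with the observations of Glauberman and Norton \cite{GN}. Each node needs its own embedding. One would like a single construction which starts from the Lie group $E_8(\CC)$, ends with $V^\natural$, and turns elements of the Lie group into elements of the Monster.

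This article gives such a construction. It uses the subgroup $\Alt_5\times\Sym_6$ of $E_8(\CC)$ discovered by Borovik \cite{Bo,CG}. Orbifolding $V_{E_8}^{\otimes3}$ by the first factor produces $V^\natural$, and the second factor supplies both McKay's pairs and the arms of $Y_{555}$. The doubling in the Bimonster comes from the Schur multiplier of $\Alt_5$.

The standard constructions of $V^\natural$ are cyclic orbifolds of the Leech lattice VOA \cite{FLM,ALY,Ca}. Closest to ours are those of Shimakura \cite{Sh} and Griess--Lam \cite{GLex}, which use simple current extensions of $(V_{EE_8}^+)^{\otimes 3}$. Nonabelian orbifolds of lattice VOAs are studied in \cite{EG,GK}, and Miyamoto \cite{Mi21} found involutions of $V^\natural$ related to the presentation of the Bimonster. To our knowledge, the icosahedral construction and its relation with $Y_{555}$ are new.

\subsection{About the proof}

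The icosahedral subgroup $K$ fixes no vector of the Lie algebra. For its elements of order $2,3,5$, the twisted modules of $V_{E_8}$ have lowest weights $\frac12,\frac49,\frac25$. On three copies of $V_{E_8}$ these become $\frac32,\frac43,\frac65$. The denominators show that the obstruction to orbifolding vanishes. Since all three numbers exceed $1$, the orbifolds have no vectors of weight one. Ising vectors from the coset construction then identify them with $V^\natural$, by a theorem of Abe, Lam and Yamada.

An $\mathfrak{sl}_2$-calculation shows that the odd elements of $S$ interchange the two orbifolds. This places $\Sym_6\wr\Sym_3$ in the Bimonster. The central node of $Y_{555}$ is found in a subgroup $\Sym_{12}$ which centralizes a $\Sym_5$. The use of this pair of subgroups goes back to Conway and Pritchard \cite{CP}.

The results which we quote are stated in Section \ref{prelim}. One of them is recent: the fixed point subVOA of a nonsolvable group is strongly rational by a preprint of Riesen \cite{Ri}. Main Theorems 1--3 depend on it. We also use known facts about $\MM$, so we do not obtain a new existence proof for that group.

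\subsection{Statements of main results}

Let $G=\Aut(V_{E_8})\cong E_8(\CC)$ and $V=V_{E_8}^{\otimes3}$. Let $K\times S\cong\Alt_5\times\Sym_6$ be Borovik's subgroup of $G$, and let $K$ act diagonally on $V$. Orbifolds are defined in Definition \ref{deorb}.

\begin{mthm}[Theorem \ref{moonshine}]
Up to equivalence, $V$ has exactly two orbifolds $V^+$ and $V^-$ by $K$. Both are isomorphic to the Moonshine VOA $V^\natural$.
\end{mthm}

The normalizer of $K$ in $\Aut(V)$ acts canonically on $V^+\oplus V^-$. A node $nX$ of \eqref{mckay} defines a class $[nX]$ of $G$, whose centralizer has the diagram obtained by deleting that node.

\begin{mthm}[Lemma \ref{classes} and Theorem \ref{pairs}]
Every $g\in S$ lies in a class $[nX]$. The automorphism $(g^{-1},g,1)$ of $V$ preserves $V^+\cong V^\natural$ and acts on it as a product of two $2A$-involutions, lying in the class $nX$ of $\MM$. The nodes which occur are $1A$, $2A$, $3A$, $4A$, $5A$, $6A$ and $2B$.
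\end{mthm}

The nodes $4B$ and $3C$ do not come from elements of $S$. Pairs of these two types appear in our picture in a different way (Remark \ref{two}).

\begin{mthm}[Theorems \ref{bimonster} and \ref{normalizer}]
Let $b,c,d,e,f$ be Coxeter generators of $S$, in the order of the $A_5$-diagram. Let $b_i,\dots,f_i$ be the automorphisms of $V^+\oplus V^-$ induced by their copies in the $i$-th tensor factor.
\begin{enumerate}
\item Exactly one automorphism $a\neq1$ of $V^+\oplus V^-$ commutes with all of $c_i,d_i,e_i,f_i$, $i=1,2,3$.
\item The sixteen involutions $a,b_i,\dots,f_i$ generate $\Aut(V^+\oplus V^-)\cong\MM\wr2$ and satisfy the $Y_{555}$-presentation of the Bimonster.
\item The stabilizer of $V^+$ in $N_{\Aut(V)}(K)/K$ acts on $V^+$ as the maximal subgroup $(\Alt_6\times\Alt_6\times\Alt_6).(2\times\Sym_4)$ of $\MM$.
\end{enumerate}
\end{mthm}

The last result shows that the choice of $K$ is forced by the numerical conditions used in the construction.

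\begin{mthm}[Theorem \ref{rigid}]
Let $H$ be a finite subgroup of $G$ with no nonzero fixed vector in the Lie algebra. Suppose that for each $g\in H$ of order $n>1$, the $g$-twisted $V$-module has lowest weight in $1+\frac1n\ZZ_{>0}$. Then every nonidentity element of $H$ has order $2$, $3$ or $5$, and $H$ has exactly $31$ subgroups of prime order. If $H$ is not solvable, it is conjugate to $K$.
\end{mthm}

\begin{center}
{\bf\large Notation and Terminology}

\medskip
\begin{tabular}{|c|l|c|}
\hline
\bf Notation&\bf Explanation&\bf In text\\ \hline\hline
$W$, $V$&$V_{E_8}$ and $W^{\otimes3}$&\ref{notaW}\\ \hline
$G$, $\fg$, $\chi$&$E_8(\CC)$, its Lie algebra, the adjoint character&\ref{notaW}\\ \hline
$h(g)$&lowest weight of the twisted module $W(g)$&\ref{notaW}\\ \hline
$nX$, $[nX]$&a class of $\MM$ and the corresponding class of $G$&\eqref{table}\\ \hline
$K$, $S$&Borovik's $\Alt_5$ and $\Sym_6$&\ref{borovik}\\ \hline
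$\tau_u$&Miyamoto involution of the Ising vector $u$&\ref{conway}\\ \hline
$U$, $V^\pm$&$V^K$ and the two orbifolds&\ref{notapm}\\ \hline
$\GG$, $\GG_0$&$\Aut(V^+\oplus V^-)$ and the stabilizer of $V^+$&\ref{notaN}\\ \hline
$\NN$, $\bar\gamma$&normalizer of $K$ in $\Aut(V)$; image of $\gamma$ in $\GG$&\ref{notaN}, \ref{action}\\ \hline
$u_{ij}(g)$&an Ising vector of $V$&\ref{notau}\\ \hline
\end{tabular}
\end{center}

\section{Preliminary}\label{prelim}

A VOA is \emph{strongly rational} if it is simple, self-dual, rational, $C_2$-cofinite and of CFT type. Automorphisms are required to fix the conformal vector.

\subsection{Elements and subgroups of $E_8(\CC)$}

\begin{nota}\label{notaW}
Let $W=V_{E_8}$, $G=\Aut(W)$ and $\fg=W_1$, and let $\chi$ be the character of $G$ on $\fg$. Let $V=W^{\otimes3}$, so that $\Aut(V)=G\wr\Sym_3$. Unless another factor is specified, elements of $G$ act diagonally on $V$. For $g\in G$ of finite order, $W(g)$ is the irreducible $g$-twisted $W$-module, $h(g)$ is its lowest weight, and $V(g)=W(g)^{\otimes3}$.
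\end{nota}

We use the following standard facts \cite{Kac,Li}. An element $g$ of finite order is conjugate to $e^{2\pi i\lambda(0)}$ for a unique $\lambda$ in the fundamental alcove. The module $W(g)$ is realized on $V_{E_8+\lambda}$ (up to the sign convention for $\lambda$), and $h(g)=\frac12(\lambda,\lambda)$. The centralizer $C_G(g)$ is connected and reductive. It is semisimple exactly when $\lambda$ is a vertex of the alcove. The vertex belonging to the node $nX$ gives the class $[nX]$, whose elements have order $n$.
\begin{equation}\label{table}
\setlength{\arraycolsep}{3pt}
\begin{array}{c|ccccccccc}
nX&1A&2A&3A&4A&5A&6A&4B&2B&3C\\ \hline
\fg^g&E_8&A_1E_7&A_2E_6&A_3D_5&A_4A_4&A_5A_2A_1&A_7A_1&D_8&A_8\\[2pt]
h(g)&0&\frac14&\frac13&\frac38&\frac25&\frac5{12}&\frac7{16}&\frac12&\frac49\\[2pt]
8+\chi(g)&256&32&13&8&6&5&4&0&4
\end{array}
\end{equation}
The power maps are $[4A]^2=[2B]$, $[4B]^2=[2A]$, $[6A]^2=[3A]$ and $[6A]^3=[2A]$.

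\begin{thm}\label{borovik}
\begin{enumerate}
\item {\rm(\cite{Bo,CG})} $G$ has a subgroup $B=(K\times S){:}2$, with $K\cong\Alt_5$ and $S\cong\Sym_6$, which lies in no proper closed subgroup of positive dimension.
\item {\rm(\cite[1.10, 4.5, 4.6]{Lu})} All subgroups $\Alt_5$ of $G$ with finite centralizer are conjugate. Their elements of order $2,3,5$ lie in $[2B]$, $[3C]$, $[5A]$.
\end{enumerate}
\end{thm}

Since $B\le N_G(K)$, the group $N_G(K)$ is finite. Hence $\fg^K=0$, and (2) applies to $K$.

\subsection{Orbifolds}

Let $H$ be a finite subgroup of $G$. We have $h(g)>0$ for $g\ne1$, so the positivity hypotheses in the references below are satisfied.

\begin{thm}\label{orbthm}
\begin{enumerate}
\item {\rm(\cite[Theorem 1.4]{Ri}, which uses \cite{McR2})} $V^H$ is strongly rational.
\item {\rm(\cite{DRX})} For $g\in H$, the group $C_H(g)$ acts projectively on $V(g)$ by operators $\phi(x)$ with $\phi(x)Y(v,z)\phi(x)^{-1}=Y(xv,z)$. The multiplicity spaces of its irreducible constituents are irreducible $V^H$-modules. As $g$ runs over class representatives, every irreducible $V^H$-module arises exactly once.
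\item {\rm(\cite{Ki,McR1,DNR})} For some $\beta\in H^3(H,\CC^\times)$, the modular tensor category of $V^H$-modules is equivalent to the Drinfeld center $\mathcal Z(\mathrm{Vec}_H^\beta)$. Here $V$ corresponds to the algebra of functions on $H$, and the submodules of $V(g)$ correspond to objects supported on the class of $g$.
\end{enumerate}
\end{thm}

The class $\beta$ is the \emph{anomaly} of $H$. Let $g\in H$ have order $n$. On a simple object supported on the class of $g$, the $n$-th power of the twist is $\prod_{j=0}^{n-1}\beta(g,g^j,g)^{\pm1}$. This number determines the restriction of $\beta$ to $\la g\ra$. Since the twist is $e^{2\pi iL(0)}$, we get the familiar criterion (cf. \cite{EMS})
\begin{equation}\label{cyclic}
\beta|_{\la g\ra}=1\quad\Longleftrightarrow\quad 3h(g)\in\tfrac1n\ZZ .
\end{equation}

\begin{de}\label{deorb}
An \emph{orbifold of $V$ by $H$} is a strongly rational holomorphic VOA $X$, containing $V^H$ with the same conformal vector, such that $V^H$ is the only irreducible $V^H$-module which occurs in both $X$ and $V$. An \emph{equivalence} of orbifolds is an isomorphism which is the identity on $V^H$.
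\end{de}

The next statement is known (cf. \cite{EG,GK}). We indicate how it follows from the literature.

\begin{prop}\label{orbprop}
Suppose that $\beta=1$.
\begin{enumerate}
\item The equivalence classes of orbifolds of $V$ by $H$ are in bijection with $H^2(H,\CC^\times)$.
\item Each orbifold is a direct sum of irreducible $V^H$-modules, with one summand from $V(g)$ for each class representative $g$.
\item Its group of self-equivalences is $\mathrm{Hom}(H,\CC^\times)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite{HKL,CKM}, strongly rational holomorphic extensions of $V^H$ correspond to Lagrangian algebras in $\mathcal Z(\mathrm{Vec}_H)$, and equivalences correspond to algebra isomorphisms. The objects of this category are $H$-graded $H$-modules. An extension is an orbifold exactly when the component of degree $1$ of its algebra is $\CC$. By Davydov's classification \cite[Section 3]{Da}, such Lagrangian algebras are the twisted group algebras $\CC^\psi[H]$ with the conjugation action, one for each $\psi\in H^2(H,\CC^\times)$. Their homogeneous components have dimension one, which gives (2). An automorphism multiplies the component of degree $g$ by a scalar $\mu(g)$, and the only condition is that $\mu$ be a homomorphism.
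\end{proof}

\subsection{Ising vectors, the Monster and the Bimonster}

An \emph{Ising vector} is a conformal vector $u$ which generates the simple Virasoro VOA $L(\frac12,0)$. Its Miyamoto involution $\tau_u$ is $-1$ on the isotypic component of $L(\frac12,\frac1{16})$ and $1$ on the other components. Two Ising vectors are \emph{orthogonal} if their Virasoro algebras commute. For Ising vectors $u,v$ we write $u_{(3)}v=(u,v)\one$. Recall that $\Aut(V^\natural)=\MM$ \cite{FLM}.

\begin{thm}[\cite{Co,Mi,Ho}]\label{conway}
The map $u\mapsto\tau_u$ is a bijection from the Ising vectors of $V^\natural$ to the class $2A$. The product $\tau_u\tau_v$ lies in one of the classes $nX$ of \eqref{mckay}, and $2^{10}(u,v)$ is the entry below $nX$ in the last row of \eqref{table}.
\end{thm}

\begin{thm}[{\cite[Theorem A.1]{ALY}}]\label{aly}
Let $X$ be a strongly rational holomorphic VOA of central charge $24$ with $X_1=0$. If $X$ contains two orthogonal Ising vectors, then $X\cong V^\natural$.
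\end{thm}

The following is read off from Norton's list of the eight classes of subgroups $\Alt_5$ in $\MM$ and their centralizers.

\begin{thm}[{\cite[Table 3]{No2}; see also \cite[Section 4]{DLPP}}]\label{norton}
The subgroups $\Alt_5$ of $\MM$ whose centralizer contains $\Alt_6\times\Alt_6$ form one conjugacy class. Their centralizers are isomorphic to $\Alt_{12}$.
\end{thm}

\begin{thm}[\cite{CNS,Iv,No1}]\label{IN}
The group $\MM\wr2$ is presented by the Coxeter relations of \eqref{Y} together with $(ab_1c_1ab_2c_2ab_3c_3)^{10}=1$.
\end{thm}

\section{The icosahedral orbifolds}

In this section we construct the two orbifolds, let the normalizer of $K$ act on them, and identify them with $V^\natural$.

\subsection{Construction}

\begin{lem}\label{anomaly}
If $g\in K$ has order $n>1$, then $V(g)$ has lowest weight $1+\frac1n$. The anomaly of $K$ is trivial.
\end{lem}

\begin{proof}
By Theorem \ref{borovik} and \eqref{table}, $3h(g)=\frac32,\frac43,\frac65$ for $n=2,3,5$. By \eqref{cyclic}, $\beta$ is trivial on every cyclic subgroup of $K$. The Sylow $3$- and $5$-subgroups are cyclic. A Sylow $2$-subgroup is a four-group, and $\beta$ is trivial on it by Lemma \ref{four}. A cohomology class which is trivial on all Sylow subgroups is trivial.
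\end{proof}

\begin{nota}\label{notapm}
Put $U=V^K$. The Schur multiplier of $K$ has order $2$, so by Proposition \ref{orbprop} there are exactly two orbifolds of $V$ by $K$. We call them $V^+$ and $V^-$. Since $K$ is perfect, neither has a nontrivial self-equivalence.
\end{nota}

\begin{lem}\label{weightone}
$V^+_1=V^-_1=0$.
\end{lem}

\begin{proof}
We have $U_1=(\fg^K)^{\oplus3}=0$. The other summands in Proposition \ref{orbprop}(2) have no vectors of weight one, by Lemma \ref{anomaly}.
\end{proof}

\begin{rem}
The group algebra of the binary icosahedral group $SL(2,5)$ is $\CC[K]\oplus\CC^\psi[K]$, where $\psi$ is the nontrivial class. It therefore corresponds to $V^+\oplus V^-$, which we call the \emph{binary icosahedral orbifold}. The principle that a trivially acting center splits an orbifold into a direct sum is known in physics as decomposition \cite{HHPSA}.
\end{rem}

\subsection{The action of Borovik's group}

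\begin{nota}\label{notaN}
Let $\GG=\Aut(V^+\oplus V^-)$. It permutes the two simple ideals $V^\pm$, and $\GG_0$ denotes the stabilizer of $V^+$. Elements of $\GG\setminus\GG_0$ are called \emph{odd}. Let $\NN$ be the normalizer of the diagonal $K$ in $\Aut(V)$. It is the finite group generated by $C_G(K)^3$, the diagonal $N_G(K)$ and $\Sym_3$.
\end{nota}

\begin{lem}\label{action}
For $\gamma\in\NN$ there is a unique $\bar\gamma\in\GG$ which acts as $\gamma$ on the diagonal copy of $U$ in $V^+\oplus V^-$. The map $\gamma\mapsto\bar\gamma$ is a homomorphism with kernel $K$.
\end{lem}

\begin{proof}
The automorphism $\gamma$ preserves $U$. Let $\iota:U\to X$ be an orbifold. Pulling back by $\gamma$ permutes the irreducible $U$-modules which occur in $V$, because $\gamma$ is an automorphism of $V$. Hence $\iota\circ\gamma:U\to X$ is again an orbifold. So $\gamma$ permutes the two equivalence classes, and the resulting equivalences define $\bar\gamma$.

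An element of $\GG$ which is trivial on $U$ cannot be odd, since $V^+$ and $V^-$ are inequivalent. It is then trivial by \ref{notapm}. This proves that $\bar\gamma$ is unique and that the map is a homomorphism. Its kernel is the pointwise stabilizer of $V^K$ in $\NN$, which is $K$ by quantum Galois theory \cite{HMT}.
\end{proof}

The next lemma is the reason that the Bimonster appears.

\begin{lem}\label{swap}
Let $r\in S$ lie in the class $[2A]$ and put $\gamma=(r,1,1)$. Then $\bar\gamma$ is odd.
\end{lem}

\begin{proof}
The algebra $\fg^r$ has an ideal $\fa\cong\mathfrak{sl}_2$. The group $K\le C_G(r)$ acts on $\fa$ without fixed vectors, hence faithfully. Let $F=\la t,s\ra$ be a four-group in $K$, so that $F=C_K(t)$.

Choose a maximal torus of $C_G(r)$ which contains $t$, and let $\pm\alpha$ be the roots of $\fa$ for this torus. Then $r=e^{\pi i\alpha(0)}$, and $t=e^{2\pi i\lambda(0)}$ for some $\lambda$. Since $t$ acts on $\fa$ as an involution, $(\lambda,\alpha)\in\frac12+\ZZ$, and the fixed space of $t$ in $\fa$ is $\CC\alpha$. A four-group of automorphisms of $\mathfrak{sl}_2$ fixes no nonzero vector, so $s\alpha=-\alpha$.

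On $W(t)$ the eigenvalues of $\alpha(0)$ lie in $\frac12+\ZZ$. The operator $R=e^{\pi i\alpha(0)}$ on $W(t)$ implements $r$ and satisfies $R^2=-1$. If $\Sigma$ is an operator on $W(t)$ which implements $s$, then $\Sigma\alpha(0)\Sigma^{-1}=-\alpha(0)$, and so
\[
\Sigma R\Sigma^{-1}=R^{-1}=-R .
\]
Thus the operators $\phi(\gamma)=R\otimes1\otimes1$ and $\phi(s)=\Sigma\otimes\Sigma\otimes\Sigma$ on $V(t)$ anticommute.

We may take $\phi(t)=e^{2\pi iL(0)}$, which commutes with $\phi(s)$. By Theorem \ref{orbthm}(2), the irreducible $U$-submodules of $V(t)$ are the joint eigenspaces of $\phi(t)$ and $\phi(s)$, and they are pairwise nonisomorphic. Exactly one of them, say $M$, occurs in $V^+$. The pullback of $M$ by $\gamma$ is isomorphic to $\phi(\gamma)^{-1}M$, which is a different joint eigenspace. So this pullback does not occur in $V^+$, and $\bar\gamma$ cannot preserve $V^+$.
\end{proof}

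\begin{lem}\label{classes}
The odd involutions of $S\cong\Sym_6$ lie in $[2A]$ and the even involutions lie in $[2B]$. The elements of order $3,4,5,6$ lie in $[3A]$, $[4A]$, $[5A]$, $[6A]$. For $(g_1,g_2,g_3)\in S^3$, the image in $\GG$ is odd exactly when $g_1g_2g_3$ is an odd permutation.
\end{lem}

\begin{proof}
Let $g\in S$. The connected group $C_G(g)$ acts trivially on the center of $\fg^g$, and it contains $K$. As $\fg^K=0$, that center is zero. So $g$ lies in one of the nine classes $[nX]$. This settles the orders $5$ and $6$.

In $\Sym_6$, every odd involution is the cube, and every element of order $3$ is the square, of an element of order $6$. These elements therefore lie in $[2A]$ and $[3A]$, respectively. By Lemma \ref{swap}, the homomorphism $S\to\GG/\GG_0$ given by the first tensor factor is nontrivial, so it is the sign character. The other two factors are conjugate to the first, and the last assertion follows.

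By Lemma \ref{swap} again, an even involution is not in $[2A]$, so it is in $[2B]$. The square of an element of order $4$ is an even involution, so such an element is in $[4A]$.
\end{proof}

\subsection{Identification with $V^\natural$}

The following vectors come from the coset construction \cite{GKO}. Pairs of Ising vectors of this kind were attached to the nodes of \eqref{mckay} in \cite{LYY,GL3C}, in the language of lattices.

\begin{nota}\label{notau}
Let $\{x_k\}$ be a basis of $\fg$ with $x_k(1)x_l=\delta_{kl}\one$, and let $\omega$ be the conformal vector of $W$. A superscript indicates a tensor factor of $V$. For $g\in G$ and $1\le i<j\le3$, put
\[
u_{ij}(g)=\frac1{32}\Big(\omega^i+\omega^j-\sum_k x_k^i(-1)\,(gx_k)^j(-1)\one\Big).
\]
We abbreviate $u_{12}(g)$ to $u(g)$.
\end{nota}

\begin{lem}\label{ising}
\begin{enumerate}
\item $u(g)$ is an Ising vector, and $\tau_{u(g)}=(g^{-1},g,1)\cdot(12)$ on $V$.
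\item $(u(1),u(g))=(8+\chi(g))/2^{10}$.
\item If $g\in S$, then $u(g)\in U$.
\item If $g\in[2B]$, then $u(1)$ and $u(g)$ are orthogonal.
\end{enumerate}
The same statements hold for the other pairs $i<j$.
\end{lem}

\begin{proof}
The vectors $x^1+x^2$, $x\in\fg$, generate the affine VOA of level $2$. The dual Coxeter number of $\fg$ is $30$, so $\omega=\frac1{62}\sum x_k(-1)^2\one$, and the Sugawara vector at level $2$ is $\omega'=\frac1{64}\sum(x_k^1+x_k^2)(-1)^2\one$. Expanding gives $u(1)=\omega^1+\omega^2-\omega'$. This is a conformal vector of central charge $16-\frac{2\cdot248}{32}=\frac12$, and it is an Ising vector by unitarity \cite{GKO}.

The operator $u(1)_{(1)}$ kills $x^1+x^2$ and $x^3$. The vectors $x^1-x^2$ are primary at level $2$ and span an adjoint module, so $u(1)_{(1)}$ acts on them by $1-\frac{30}{32}=\frac1{16}$. Hence $\tau_{u(1)}$ agrees with the transposition $(12)$ on $V_1$, which generates $V$. Since $u(g)=(1,g,1)u(1)$, we get (1) by conjugation.

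For (2), $(\omega,\omega)=4$, the three terms in the definition of $u(g)$ are mutually perpendicular, and the two sums have inner product $\chi(g)$. For (3), $u(1)$ is fixed by the diagonal $G$, and $(1,g,1)$ commutes with $K$.

For (4), choose a unitary structure on $W$ preserved by $g$. Then $u=u(1)$ and $v=u(g)$ are real quasi-primary vectors, and $u_{(1)}$ is positive semidefinite. By (2) and \eqref{table},
\[
(v,u_{(1)}v)=(v_{(1)}v,u)=2(v,u)=0 .
\]
So $u_{(1)}v=0$. Thus $v$ is a vacuum vector for the Virasoro algebra of $u$, and the two Virasoro algebras commute.
\end{proof}

\begin{thm}\label{moonshine}
$V^+\cong V^-\cong V^\natural$. Consequently $\GG\cong\MM\wr2$.
\end{thm}

\begin{proof}
Both VOAs are strongly rational and holomorphic of central charge $24$, and they have no vectors of weight one by Lemma \ref{weightone}. Let $g$ be an even involution of $S$. By Lemmas \ref{classes} and \ref{ising}, $u(1)$ and $u(g)$ are orthogonal Ising vectors of $U$. Now apply Theorem \ref{aly}.
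\end{proof}

\begin{rem}
Here is a numerical check, which is not used in the proofs. The classes $1,2,3,5,5'$ of $K$ contribute
\[
3372+49152+65610+39375+39375=196884
\]
to the weight two space of $V^\pm$. The first term is $\frac1{60}(196884+15\cdot276+20\cdot54+24\cdot9)$, the average of the traces of $K$ on $V_2$. The others are $\frac12\dim V(g)_2$ for $g$ of order $2$, and $\dim V(g)_2$ for $g$ of order $3$ or $5$.
\end{rem}

\section{McKay pairs}

\begin{thm}\label{pairs}
Let $g\in S$ lie in the class $[nX]$ of $G$. Let $x$ and $y$ be the Miyamoto involutions of $V^+\cong V^\natural$ defined by $u(g)$ and $u(1)$. Then $x,y\in2A$, the product $xy$ is induced by $(g^{-1},g,1)$, and $xy$ lies in the class $nX$ of $\MM$. The same holds for $V^-$.
\end{thm}

\begin{proof}
An Ising vector $u\in U$ defines Miyamoto involutions on $V$, on $V^+$ and on $V^-$, and these agree on $U$. By the uniqueness in Lemma \ref{action}, the image in $\GG$ of the first is the direct sum of the other two. Lemma \ref{ising}(1) now shows that $xy$ is the restriction to $V^+$ of the image of $(g^{-1},g,1)$.

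An automorphism of $V^+$ which is trivial on $U$ is trivial. So the order of $xy$ is the order of $(g^{-1},g,1)$ on $U$, which is $n$ by Lemma \ref{action}. By Lemma \ref{ising}(2), $2^{10}(u(1),u(g))=8+\chi(g)$. The nine columns of \eqref{table} are distinguished by $n$ and the entry in the last row. Hence $xy\in nX$ by Theorem \ref{conway}.
\end{proof}

A subgroup $\Sym_5$ of $S$ has seven conjugacy classes. By Lemma \ref{classes}, they correspond bijectively to the nodes $1A,\dots,6A,2B$. For these nodes, the label equals the order of $xy$ because both are the order of the same element $g$ of $E_8(\CC)$.

\section{The Bimonster}

Write $\GG=(\MM\times\MM)\la\sigma\ra$, where $\sigma$ interchanges the factors, and let $\pi_\pm:\GG_0\to\MM$ be the two projections. Every odd involution is conjugate to $\sigma$. A prime on a group denotes its derived subgroup.

\subsection{Tripods}

\begin{de}
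A \emph{tripod} is a triple $(P_1,P_2,P_3)$ of pairwise commuting subgroups of $\GG$, each isomorphic to $\Sym_6$ and none contained in $\GG_0$.
\end{de}

For a tripod, the product $P=P_1P_2P_3$ is direct and $P_i\cap\GG_0=P_i'$. By Lemmas \ref{action} and \ref{classes}, the images of the three factors of $S^3$ form a tripod. The next three lemmas apply to any tripod, with the indices in any order.

\begin{lem}\label{sym12}
Let $T\le P_3$ be isomorphic to $\Sym_5$.
\begin{enumerate}
\item $C_{\MM}(\pi_+T')\cong\Alt_{12}$, and $\pi_+$ maps $C_{\GG_0}(T)$ isomorphically onto it.
\item $C_\GG(T)\cong\Sym_{12}$. The twelve points split into $6$-sets $\Omega_1,\Omega_2$ with $P_i=\Sym(\Omega_i)$ for $i=1,2$.
\item $C_\GG(P_1P_2)=P_3$ and $C_\GG(P)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $\pi_+$ on $P'\cong\Alt_6^{\,3}$ is a product of some of the $P_i'$. Each $P_i'$ is normalized by an odd element. So if $P_i'$ were killed by $\pi_+$, it would also be killed by $\pi_-$, which is impossible. Hence $\pi_+$ is injective on $P'$, and Theorem \ref{norton} gives $C_\MM(\pi_+T')\cong\Alt_{12}$.

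A transposition $r$ of $T$ is odd, since $\Alt_6$ has no subgroup $\Sym_5$. It interchanges the two factors of
\[
C_{\GG_0}(T')=C_\MM(\pi_+T')\times C_\MM(\pi_-T').
\]
Its fixed points in this product form $C_{\GG_0}(T)$. This proves (1).

The group $C_\GG(T)$ contains odd elements of $P_1$, so it contains $\Alt_{12}$ with index $2$. It is therefore $\Sym_{12}$ or $2\times\Alt_{12}$. In the second case $P_1P_2$, which has trivial center, would embed in $\Alt_{12}$, contrary to Lemma \ref{young}. The same lemma gives the rest of (2).

For (3), apply (2) to a subgroup $\Sym_5$ of $P_1$. Its centralizer is a $\Sym_{12}$ which contains $C_\GG(P_1P_2)$, and in which the centralizer of $P_2$ is $P_3$. Finally, $C_\GG(P)=Z(P_3)=1$.
\end{proof}

\begin{lem}\label{transitive}
Let $(P_1,P_2,P_3)$ and $(Q_1,Q_2,Q_3)$ be tripods, and let $T\le P_3$ and $R\le Q_3$ be isomorphic to $\Sym_5$. Some element of $\GG$ conjugates $R$ to $T$ and $Q_i$ to $P_i$ for $i=1,2,3$.
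\end{lem}

\begin{proof}
After conjugating, we may assume that $\sigma$ is a transposition of both $R$ and $T$. Choose an isomorphism $\theta:R\to T$ which fixes $\sigma$. By Theorem \ref{norton}, the embeddings $\pi_+$ and $\pi_+\theta$ of $R'$ in $\MM$ have conjugate images. If $q\in Q_1$ is odd, then $\pi_+(\sigma q)$ induces an outer automorphism of $\pi_+R'$. So the embeddings themselves are conjugate: there is $m\in\MM$ with
\[
\pi_+\theta(x)=m\,\pi_+(x)\,m^{-1}\qquad\text{for all }x\in R'.
\]
Since $\pi_-(x)=\pi_+(\sigma x\sigma)$, the same equation holds for $\pi_-$. Thus $(m,m)$, which commutes with $\sigma$, conjugates $R$ to $T$.

We may now assume that $R=T$. By Lemma \ref{sym12}(2), an element of $C_\GG(T)$ conjugates $Q_1,Q_2$ to $P_1,P_2$. It then conjugates $Q_3$ to $P_3$, by Lemma \ref{sym12}(3).
\end{proof}

\subsection{The central node}

The group $\Sym_6$ has two classes of subgroups $\Sym_5$, and its outer automorphisms interchange them. In a faithful action on six points, the members of one class fix a point and the members of the other are transitive. So there are eight $P$-classes of triples $(T_1,T_2,T_3)$ with $\Sym_5\cong T_i\le P_i$. Call a triple \emph{centered} if $C_\GG(T_1T_2T_3)\ne1$.

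\begin{lem}\label{centered}
Exactly two of the eight classes are centered, and they differ in every coordinate. For a centered triple, $T_1$ and $T_2$ fix points $p_1\in\Omega_1$ and $p_2\in\Omega_2$, and $C_\GG(T_1T_2T_3)$ is generated by the transposition $(p_1\,p_2)$ of $C_\GG(T_3)\cong\Sym_{12}$.
\end{lem}

\begin{proof}
We compute the centralizer of $T_1T_2$ in $C_\GG(T_3)$. The group $T_1T_2$ has two nontrivial orbits. Its actions on them have different kernels and are $2$-transitive of degree $5$ or $6$. So the centralizer fixes both orbits pointwise, and is the symmetric group on the fixed points of $T_1T_2$. It is nontrivial exactly when both $T_1$ and $T_2$ fix a point. Hence each class of $T_3$ belongs to exactly one centered class of triples. By symmetry, the same is true in the other two coordinates.
\end{proof}

\begin{nota}\label{notaT}
From now on, $P_i$ is the image in $\GG$ of the $i$-th factor of $S^3$, and $g_i\in P_i$ is the element given by $g\in S$. Fix Coxeter generators $b,c,d,e,f$ of $S$. Put $T=\la c,d,e,f\ra$ and $T_i=\la c_i,d_i,e_i,f_i\ra$.
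\end{nota}

\begin{thm}\label{bimonster}
The group $C_\GG(T_1T_2T_3)$ is generated by an odd involution $a$. The elements $a,b_i,c_i,d_i,e_i,f_i$ generate $\GG$ and satisfy the presentation of Theorem \ref{IN}.
\end{thm}

\begin{proof}
A cyclic permutation of the tensor factors of $V$ permutes the two centered classes. It has order $3$, so it fixes each of them. The centered classes are therefore the two whose three coordinates come from the same class of $S$. In particular $(T_1,T_2,T_3)$ is centered, and $C_\GG(T_1T_2T_3)=\la a\ra$ with $a=(p_1\,p_2)$.

The action of $P_1$ on $\Omega_1$ is its action on the cosets of $T_1$. So $b_1$ is a transposition which moves $p_1$, and $(ab_1)^3=1$. In particular $a$ is odd. The group $\Sym_3$ normalizes $T_1T_2T_3$ and hence centralizes $a$. Thus $(ab_2)^3=(ab_3)^3=1$, and all the Coxeter relations of \eqref{Y} hold.

It remains to compare our involutions with generators $a^*,b_i^*,\dots,f_i^*$ of $\GG$ given by Theorem \ref{IN}. The latter are conjugate to each other and generate $\GG$, so they are odd. The $i$-th arm generates a quotient $Q_i$ of $\Sym_6$. If $|Q_i|=2$, then $b_i^*=c_i^*$. The Coxeter relations then make $a^*$ equal to $b_i^*$ and, in turn, to all the other generators. This is absurd, so $(Q_1,Q_2,Q_3)$ is a tripod.

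Put $R_i=\la c_i^*,d_i^*,e_i^*,f_i^*\ra$. The triple $(R_1,R_2,R_3)$ is centralized by $a^*$, so it is centered. By Lemma \ref{transitive}, we may assume that $Q_i=P_i$ for all $i$ and that $R_3=T_3$. By Lemma \ref{centered}, $R_i$ is then conjugate to $T_i$ in $P_i$. The automorphism of $P_i$ which sends $b_i^*,\dots,f_i^*$ to $b_i,\dots,f_i$ maps $R_i$ to $T_i$, so it is inner. After conjugation by an element of $P$, the starred and unstarred arms agree. Then $a^*$ is a nontrivial element of $C_\GG(T_1T_2T_3)$, and so $a^*=a$.
\end{proof}

The central node can also be described by the Ising vectors of the previous section.

\begin{coro}
The restriction of $a$ to $V^+$ is the unique isomorphism $V^+\to V^-$ which fixes all the vectors $u_{ij}(g)$ with $g\in T$.
\end{coro}

\begin{proof}
The Miyamoto involutions of these vectors lie in the image of $T\wr\Sym_3$, which commutes with $a$. Since $u\mapsto\tau_u$ is injective, $a$ fixes the vectors.

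Two such isomorphisms differ by an automorphism of $V^+$ which commutes with these Miyamoto involutions. It then commutes with the images of $(g^{-1},g,1)$, $(g^{-1},1,g)$ and $(1,g^{-1},g)$ for all $g\in T$. Taking commutators, we see that it centralizes $\pi_+(T_1'T_2'T_3')$. By Lemma \ref{sym12}(1), it lies in the centralizer in $\Alt_{12}$ of a subgroup $\Alt_5\times\Alt_5$ with orbits of lengths $5,5,1,1$. That centralizer is trivial.
\end{proof}

\subsection{The image of the normalizer}

\begin{thm}\label{normalizer}
The map of Lemma \ref{action} induces an isomorphism $\NN/K\cong N_\GG(P)$. The stabilizer of $V^+$ in this group acts faithfully on $V^+$, as a maximal subgroup $\Alt_6^{\,3}.(2\times\Sym_4)$ of $\MM$.
\end{thm}

\begin{proof}
The first factor of $C_G(K)^3$ embeds in $C_\GG(P_2P_3)=P_1$. So $C_G(K)=S$, and $N_G(K)=B$ by comparing orders. Hence $\NN/K$ has order $12|P|$, and its image normalizes $P$.

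By Lemma \ref{sym12}(3), $N_\GG(P)/P$ embeds in $\mathit{Out}(P)\cong2\wr\Sym_3$. It preserves the pair of centered classes, whose stabilizer is $2\times\Sym_3$. So $|N_\GG(P)|\le12|P|$, and the first assertion follows.

The stabilizer of $V^+$ has order $6|P|=48\,|\Alt_6|^3$. It is faithful on $U$, hence on $V^+$, and it normalizes $\pi_+P'\cong\Alt_6^{\,3}$. The Monster has a maximal subgroup $\Alt_6^{\,3}.(2\times\Sym_4)$ of this order \cite{Atlas,DLPP}. It is therefore enough to show that all subgroups $L_1\times L_2\times L_3\cong\Alt_6^{\,3}$ of $\MM$ are conjugate.

By Theorem \ref{norton}, we may fix a subgroup $\Alt_5$ of $L_3$. By Lemma \ref{young}, $L_1L_2$ is then determined up to conjugacy in its centralizer $\Alt_{12}$. Working in the centralizer of a subgroup $\Alt_5$ of $L_1$, we find $C_\MM(L_1L_2)=L_3$. So $L_3$ is determined as well.
\end{proof}

\begin{rem}\label{two}
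The group in Theorem \ref{normalizer} also contains pairs of types $3C$ and $4B$. The vectors $u_{12}(1)$ and $u_{23}(1)$ have inner product $4/2^{10}$, and the product of their involutions permutes the tensor factors cyclically. So they give a $3C$-pair.

By Theorem \ref{pairs}, $\pi_+(b_1b_2)\in2A$. In $C_{\GG_0}(T_3)\cong\Alt_{12}$, the element $b_1b_2$ is a double transposition, as is every involution of $P_1'$. So all involutions of $\pi_+P_1'$ lie in $2A$. Two of them whose product has order $4$ form a $4B$-pair, because the square of an element of class $4A$ lies in $2B$ \cite{Atlas}.
\end{rem}

\section{Why the icosahedron}

We now show that the properties of $K$ used in Lemmas \ref{anomaly} and \ref{weightone} single it out. The method is a count of zeros of a modular function, in the spirit of the dimension formulae in \cite{MS}.

\begin{lem}\label{valence}
Let $g\in G$ have order $n>1$. Suppose that every power $g^k\neq1$ satisfies $3h(g^k)\in1+\frac1n\ZZ_{>0}$. Then $n\in\{2,3,5\}$ and $\sum_{k=1}^{n-1}\chi(g^k)=-8$.
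\end{lem}

\begin{proof}
For $z$ in the upper half plane, put $q=e^{2\pi iz}$ and
\[
Z(i,j;z)=\mathrm{tr}_{V(g^i)}\,\phi(g)^j\,q^{L(0)-1}.
\]
The central charge is $24$ and $3h(g)\in\frac1n\ZZ$. By \cite{DLM} and \cite[Section 5]{EMS}, these functions are holomorphic, and the operators $\phi(g)$ can be normalized, with $\phi(g)=g$ on $V$, so that $Z(i,j;\gamma z)=Z((i,j)\gamma;z)$ for all $\gamma\in SL(2,\ZZ)$. Hence
\[
\Phi(z)=\prod_{k\in(\ZZ/n\ZZ)^\times}Z(0,k;z)
\]
is a nonzero modular function for $\Gamma_0(n)$ with no poles in the upper half plane.

At $\infty$, $\Phi$ has a pole of order $\varphi(n)$. At any other cusp, each factor becomes a trace on some $V(g^i)$ with $g^i\ne1$, so $\Phi$ vanishes there. The cusp $0$ has width $n$, so each factor vanishes at $0$ to order at least one. These $\varphi(n)$ zeros already balance the pole. Therefore $\Phi$ has no other zeros, and $\Gamma_0(n)$ has only two cusps. It follows that $n$ is prime.

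The function $\eta(z)^{24}/\eta(nz)^{24}$ has the same divisor and the same leading coefficient as $\Phi$, so the two are equal. Their expansions begin
\[
q^{1-n}(1-24q+\cdots)\qquad\text{and}\qquad q^{1-n}\Big(1+3\sum_{k=1}^{n-1}\chi(g^k)\,q+\cdots\Big).
\]
So the sum is $-8$, and $n\dim\fg^g=248-8=240$. The primes dividing $240$ are $2$, $3$ and $5$.
\end{proof}

\begin{thm}\label{rigid}
Let $H$ be a finite subgroup of $G$ with $\fg^H=0$, such that $3h(g)\in1+\frac1n\ZZ_{>0}$ whenever $g\in H$ has order $n>1$. Then the nonidentity elements of $H$ have order $2$, $3$ or $5$, and $H$ has exactly $31$ subgroups of prime order. If $H$ is not solvable, it is conjugate to $K$.
\end{thm}

\begin{proof}
Lemma \ref{valence} applies to every nonidentity element of $H$. So the subgroups of prime order partition $H\setminus\{1\}$. If there are $m$ of them, then
\[
0=|H|\dim\fg^H=\sum_{g\in H}\chi(g)=248-8m,
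\]
and $m=31$. In particular $|H|\le1+31\cdot4=125$. The nonsolvable groups of order at most $125$ are $\Alt_5$, $\Sym_5$, $2\times\Alt_5$ and $SL(2,5)$. The last three contain elements of order $6$. So a nonsolvable $H$ is isomorphic to $\Alt_5$, and it is conjugate to $K$ by Theorem \ref{borovik}(2).
\end{proof}

For $K$, the $31$ subgroups correspond to the $15+10+6$ rotation axes of the icosahedron.

\appendix
\section{Two facts about finite groups}

\begin{lem}\label{four}
Let $F$ be a four-group. A class in $H^3(F,\CC^\times)$ which is trivial on all three subgroups of order $2$ is trivial.
\end{lem}

\begin{proof}
Write $F=\mathbb F_2^2$. By the K\"unneth formula, $H^3(F,\CC^\times)$ has order $8$. For $1\le i\le j\le2$, the function $(x,y,z)\mapsto(-1)^{x_iy_jz_j}$ is a normalized $3$-cocycle. A normalized cocycle $\beta$ is nontrivial on $\la v\ra$ exactly when $\beta(v,v,v)=-1$. The functions $v_1$, $v_1v_2$, $v_2$ on $F\setminus\{0\}$ are linearly independent over $\mathbb F_2$. So restriction to the three subgroups maps $H^3(F,\CC^\times)$ onto a group of order $8$, and is therefore injective.
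\end{proof}

\begin{lem}\label{young}
Let $L_1\times L_2\le\Sym_{12}$ with $L_i\cong\Alt_6$. Then $L_i=\Alt(\Omega_i)$ for complementary $6$-sets $\Omega_1,\Omega_2$. Consequently, every subgroup $\Sym_6\times\Sym_6$ of $\Sym_{12}$ has the form $\Sym(\Omega_1)\times\Sym(\Omega_2)$, and none lies in $\Alt_{12}$.
\end{lem}

\begin{proof}
A nontrivial orbit of $\Alt_6$ has length at least $6$, so $L_1$ has at most two of them. The perfect group $L_2$ preserves each one. On such an orbit the centralizer of $L_1$ is semiregular, of order at most $12$, so $L_2$ acts trivially there. Thus the supports of $L_1$ and $L_2$ are disjoint, and each has exactly six points. The second statement follows because the centralizer of $\Alt(\Omega_2)$ in $\Sym_{12}$ is $\Sym(\Omega_1)$.
\end{proof}

\end{document}
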